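# Viterbo's conjecture for centrally symmetric convex bodies in dimension four

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Viterbo's volume–capacity inequality for every centrally symmetric convex body in $\mathbb R^4$. This answers a question of Haim-Kislev and Ostrover in dimension four. We also show that, without symmetry, the inequality fails for convex bodies arbitrarily close to the ball in the Hausdorff metric.

## 1. Introduction

Equip $\mathbb R^{2n}=\mathbb C^n$ with $\lambda=\frac12\sum(x_jdy_j-y_jdx_j)$ and $\omega=d\lambda$. Let $c(K)$ be the Ekeland–Hofer–Zehnder capacity of a convex body $K$. For smooth $K$ it is the least action of a closed characteristic on $\partial K$. Viterbo [V] conjectured that
$$c(K)^n\le n!\,\operatorname{vol}(K),\tag{1.1}$$
and that the same holds for every normalized capacity.

**Previous results.** The inequality holds up to a factor $C^n$ [AMO]. It holds sharply in a $C^2$-neighbourhood of the ball [ABHS, AB, ABE]. Abbondandolo, Lange and Mazzucchelli [ALM] extended the local theory to Besse contact 3-manifolds and higher systolic ratios. Globally, (1.1) is false: Haim-Kislev and Ostrover [HKO] disproved it with a product of two pentagons in $\mathbb R^4$. They asked whether it holds for centrally symmetric bodies [HKO, Question 1].

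The following symmetric cases were known.

- Bodies invariant under the Hopf circle action satisfy (1.1) [GHR].
- For Lagrangian products of a symmetric body and its polar, (1.1) is equivalent to the symmetric Mahler inequality [AKO], which is classical for planar factors.
- Chaidez and Tanny [CT] proved (1.1) in $\mathbb R^4$ for bodies invariant under the quaternion group of order eight. For bodies invariant under multiplication by $i$, they obtained a non-sharp bound, and the sharp one conditionally on a non-reversible Pu inequality. They list the centrally symmetric case as open.

**New results.** Let $c_k^{\rm Alt}$ denote Hutchings' elementary capacities [H1].

**Theorem A.** *Let $K=-K\subset\mathbb R^4$ be a convex body. Then*
$$c^{\rm Alt}_{d(d+1)/2}(K)\ge d\,c(K)\quad\text{for all }d\ge1,\qquad\text{and}\qquad c(K)^2\le 2\operatorname{vol}(K).$$
*If $\partial K$ is smooth and positively curved, then $c(K)^2=2\operatorname{vol}(K)$ exactly when $K$ is symplectomorphic to a ball.*

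On convex bodies in $\mathbb R^4$, $c$ equals the cylindrical capacity, which is the largest normalized capacity [AEK]. So Theorem A gives Viterbo's inequality for every normalized capacity.

The symmetry cannot be dropped even near the ball.

**Theorem B.** *There are smooth positively curved convex bodies $K_\varepsilon\subset\mathbb R^4$ that converge to the ball in $C^1$ and satisfy $c(K_\varepsilon)^2>2\operatorname{vol}(K_\varepsilon)$.*

This disproves the Hausdorff-local maximality of the ball conjectured in [HK]. It also answers the non-symmetric part of [M, Question 6] negatively.

We do not treat symmetric bodies in higher dimensions, and we do not prove that the Gromov width equals $c(K)$ in Theorem A.

**Method.** We prove that a holomorphic curve of multiplicity $d$ at the origin has action at least $d\,c(K)$. This is a bound on a Seshadri constant, in the spirit of [MP]. We work in the minimal resolution of $\mathbb C^2/\pm1$, where $c_1=0$. An extremal curve violating the bound would lie in a compact moduli space (§5). This forces it to have a single end, at an orbit of low index (§4). Convexity and symmetry then force multiplicity one (§3).

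Section 4 builds on automatic transversality [HLS, W1] and on Shevchishin's idea [S] that cusps produce saddle points. We prove the version that we need.

## 2. Setting and standard tools

In §§2–5, $K=-K\subset\mathbb C^2$ has smooth positively curved boundary $Y$, and $c=c(K)$. We assume that all closed Reeb orbits of $\lambda$ on $\bar Y=Y/\pm1$ are nondegenerate. The same then holds on $Y$. Every closed orbit in $\bar Y$ has period at least $c/2$.

Fix a closed ball $B_r\subset\operatorname{int}K$ centred at $0$, and identify $\mathbb C^2\setminus\operatorname{int}K$ with $[0,\infty)\times Y$. We consider $\omega$-compatible almost complex structures $J$ that are invariant under $-1$, equal $i$ on $B_r$, and are cylindrical on $[0,\infty)\times Y$. Cylindrical means that $J$ is translation invariant, preserves $\xi=\ker\lambda|_Y$, and sends $\partial_s$ to the Reeb field.

Let $W$ be the minimal resolution of $\mathbb C^2/\pm1$, that is, the total space of $\mathcal O(-2)$. Let $E$ be its exceptional sphere and $p:\mathbb C^2\setminus0\to W\setminus E$ the double cover. Each $J$ induces a structure on $W$, also called $J$, for which $E$ is holomorphic. It is compatible with a symplectic form that is Kähler over $B_r$ and equals $\omega$ elsewhere. Put $O=p(\operatorname{int}K\setminus B_r)$. Since $H_2(W)=\mathbb Z[E]$ and $E\cdot E=-2$, every nonconstant closed holomorphic curve in $W$ covers $E$.

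A *curve* will mean a $J$-holomorphic map from a connected punctured Riemann surface $\dot\Sigma$ to $\mathbb C^2$ or $W$, with at least one puncture, positively asymptotic to closed Reeb orbits. Its *action* $A$ is the sum of their periods. It is *simple* if it is not a multiple cover.

For a curve $u$ in $\mathbb C^2$, let $\operatorname{mult}_0u$ be the sum of its orders of vanishing at the points of $u^{-1}(0)$. In the chart $(z_1^2,z_2/z_1)$ of $W$, the sphere $E$ is $\{z_1^2=0\}$. Hence $p\circ u$ extends to a curve in $W$ with
$$A(p\circ u)=A(u),\qquad (p\circ u)\cdot E=2\operatorname{mult}_0u.\tag{2.1}$$
Conversely, pulling back $p$ along a curve $v$ in $W$ and removing singularities gives a possibly disconnected curve $\tilde v$ in $\mathbb C^2$ with
$$A(\tilde v)=2A(v),\qquad \operatorname{mult}_0\tilde v=v\cdot E.$$
By Stokes' theorem its area in $B_r$ is at most its action. Lelong's inequality therefore gives
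$$\pi r^2\,(v\cdot E)\le 2A(v).\tag{2.2}$$

Since $c_1(TW)=0$, we may trivialize $\Lambda^2_{\mathbb C}TW$. This induces a global trivialization $\tau$ of $\xi$ on $\bar Y$, and hence on $Y$. Let $\rho(\gamma)$ be the rotation number of a closed orbit with respect to $\tau$. Its Conley–Zehnder index is $\lfloor\rho\rfloor+\lceil\rho\rceil$. By [HWZ2], every closed orbit in $Y$ has index at least $3$. Consequently, on $\bar Y$,
$$\rho>1\ \text{ for contractible orbits},\qquad \rho>\tfrac12\ \text{ for all orbits}.\tag{2.3}$$
For a curve $v$ in $W$ with ends $\gamma_1,\dots,\gamma_n$, put
$$\kappa(v)=\sum_i\lceil\rho(\gamma_i)\rceil\ge1.$$

We use SFT compactness [BEHWZ] and the following four facts.

**(F1) Existence of curves** [H1]. For every $J$ as above and any $k$ points in $K$, some finite union of curves in $\mathbb C^2$ passes through the points and has total action at most $c_k^{\rm Alt}(K)$. This follows from the definition of $c_k^{\rm Alt}$ and the discreteness of the action spectrum. The capacities $c_k^{\rm Alt}$ are monotone and conformal, and $c_k^{\rm Alt}(K)^2/k\to4\operatorname{vol}(K)$.

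**(F2) Adjunction** [H2, §3]. By relative adjunction and the writhe bound, simple curves in $\mathbb C^2$ of bounded action have bounded genus. If a curve of genus $g$ in $\mathbb C^2$ has a single end, at a simple orbit $\gamma$, then
$$\operatorname{sl}(\gamma)=2g-1+2\delta.$$
Here $\operatorname{sl}$ is the self-linking number, and $\delta\ge0$ vanishes only for embedded curves.

**(F3) Moduli spaces** [W2, Lecture 7]. Let $\mathcal J$ be a Floer $C_\varepsilon$-space of smooth compatible perturbations of $J$ inside $O$. It is a separable Banach manifold. We choose it so that its tangent vectors approximate in $C^\infty$ every smooth variation of $J$ compactly supported in $O$.

Fix a genus, asymptotic orbits, and a positive intersection number with $E$. Curves with these data meet $O$. The pairs $(v,J)$, where $v$ is a simple $J$-curve with these data and $m$ marked points, form a separable Banach manifold $\mathcal M_m$. The projection to $\mathcal J$ is Fredholm of index $I+2m$, where $I$ is the Fredholm index of the curves. Write $\mathcal M_m(J)$ for its fibres. A curve is *regular* if the projection is a submersion there. For $J$ in a comeagre set, all these curves are regular, for all choices of data.

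**(F4) The normal operator** [W1, §3]. Let $Z$ be the number of zeros of $dv$, counted with multiplicity. The image of $dv$ lies in a smooth complex line subbundle $T\subset v^*TW$. The linearized Cauchy–Riemann operator $D_v$ induces a real-linear Cauchy–Riemann operator $D^N:W^{1,3}\to L^3$ on $N=v^*TW/T$. Its asymptotic operators are those of the ends, and
$$c_1^\tau(N)=-\chi(\dot\Sigma)-Z.$$
If $v$ is regular, then $D^N$ is onto and $\dim\ker D^N=I-2Z$. Moreover, normal projection $T_v\mathcal M_0(J)\to\ker D^N$ is then onto, with kernel of dimension $2Z$.

## 3. Symmetric orbits of low index

**Lemma 3.1.** *Let $\bar\gamma$ be a closed orbit in $\bar Y$ with $\rho(\bar\gamma)\le1$. Then $\bar\gamma$ is simple, its preimage $\gamma\subset Y$ is connected, and $\operatorname{sl}(\gamma)\le-1$.*

*Proof.* By (2.3), $\bar\gamma$ is simple and noncontractible. If $T_0$ is its period, then $\gamma(t+T_0)=-\gamma(t)$.

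Let $H$ be the 2-homogeneous function with $H^{-1}(1)=Y$. The Reeb field is $i\nabla H$. Its linearization along $\gamma$ is $\dot\zeta=iS(t)\zeta$, where $S=\operatorname{Hess}H>0$. Both $\gamma$ and $\dot\gamma$ solve this equation, and their symplectic complement is $\xi$.

We first choose a nowhere zero section $e$ of $\gamma^*\xi$ that descends to $\bar\gamma$, has $\tau$-winding number one there, and satisfies
$$\omega(e,\dot e-iSe)\ge0.\tag{3.1}$$
If $\rho=1$, the orbit is positive hyperbolic. Take the solution through an eigenvector and multiply it by a real exponential to make it periodic on $\bar\gamma$. If $\frac12<\rho<1$, the orbit is elliptic. In a periodic symplectic frame homotopic to $\tau$, the linearized flow on $\xi$ is rotation by $2\pi\rho t/T_0$. Let $e$ rotate by $2\pi t/T_0$ in this frame.

The planes $\Lambda(t)=\operatorname{span}(\gamma(t),e(t))$ form a $T_0$-periodic loop of Lagrangians. This loop is positive: since $\dot e-iSe\in\xi$, for $x=a\gamma+be\ne0$ we have
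$$\omega(x,\dot x)=\langle x,Sx\rangle+b^2\omega(e,\dot e-iSe)>0.$$
The radial field, the Reeb field and $\tau$ give a symplectic frame on all of $Y\cong S^3$, so we may compute Maslov indices in it. Over $[0,2T_0]$ the vector $e$ makes two turns, giving index $4$. Thus the $T_0$-periodic loop has Maslov index $2$.

All crossings of a positive loop count positively. Hence $\sum_{t\bmod T_0}\dim(\Lambda(t)\cap L)=2$ for each Lagrangian $L$. Taking $L=\Lambda(t')$ gives
$$\Lambda(t)\cap\Lambda(t')=0\qquad\text{for }t\not\equiv t'\pmod{T_0}.\tag{3.2}$$

Rescale time so that $T_0=\pi$, and apply a unitary map so that $\Lambda(0)=i\mathbb R^2$. For $t\notin\pi\mathbb Z$, write $\Lambda(t)=\{x+iP(t)x:x\in\mathbb R^2\}$ with $P$ symmetric. Positivity means that $\dot P>0$ and that $-tP(t)$ extends smoothly and positive definitely over $t=0$. These conditions are convex. Therefore
$$P_\sigma(t)=(1-\sigma)P(t)-\sigma\cot t\cdot\mathrm{Id}$$
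defines a homotopy of positive loops $\Lambda_\sigma$ from $\Lambda$ to $ie^{it}\mathbb R^2$. Each has index $2$ and so satisfies (3.2).

Extend $\gamma$ to nowhere zero sections $\gamma_\sigma(t)\in\Lambda_\sigma(t)$ with $\gamma_\sigma(t+\pi)=-\gamma_\sigma(t)$. Their radial projections to $S^3$ are transverse by positivity and embedded by (3.2). This is a transverse isotopy.

At $\sigma=1$ we have $\gamma_1(t)=ie^{it}x(t)$, where $x$ is a $\pi$-periodic loop in $\mathbb R^2\setminus0$. Deform $x$ to $(\cos2mt,\sin2mt)$ for some $m\in\mathbb Z$. In suitable unitary coordinates the knot becomes
$$2^{-1/2}(e^{iat},e^{ibt}),\qquad a=1+2m,\quad b=1-2m.$$
The section $(iz_1,-iz_2)$ of $\xi$ is tangent to the Clifford torus, so the push-off along it has linking number $ab$. This section winds $a+b$ times relative to the global section $(-\bar z_2,\bar z_1)$. Hence
$$\operatorname{sl}(\gamma)=ab-a-b=-1-4m^2.\qquad\square$$

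**Corollary 3.2.** *If a curve $v$ in $W$ has $\kappa(v)=1$, then $v\cdot E\le1$.*

*Proof.* The curve has one end, and that end satisfies $\rho\le1$. Thus $\tilde v$ is connected and has one end, at a simple orbit with $\operatorname{sl}\le-1$. By (F2) it is embedded. So $v\cdot E=\operatorname{mult}_0\tilde v\le1$. $\square$

## 4. Compact moduli spaces

**Proposition 4.1.** *Suppose that a space $\mathcal M_0(J_0)$ as in (F3) is nonempty, compact, and consists of regular curves. Then its curves have $\kappa=1$.*

We will maximize a function over the union of the curves. Fix a smooth $f:W\to\mathbb R$ and put $F(v,z_0)=f(v(z_0))$. Call $(v,z_0)\in\mathcal M_1(J)$ a *peak* if $v$ is regular, $F$ has a local maximum on $\mathcal M_1(J)$ at $(v,z_0)$, and $df\ne0$ at $v(z_0)$.

Suppose $dv$ vanishes to order $k\ge0$ at a point. Take a holomorphic coordinate $z=s+it$ centred there, and a chart of $W$ centred at the image, with $J=i$ at the centre. Then $v=az^{k+1}+O(|z|^{k+2})$ with $a\ne0$, and the fibre of $T$ is $\mathbb Ca$. If $k=1$, then $\bar\partial v=O(|v||dv|)=O(|z|^3)$, so the Taylor expansion is
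$$v=az^2+bz^3+O(|z|^4).\tag{4.1}$$
The point is an *ordinary cusp* if $a$ and $b$ are linearly independent over $\mathbb C$.

### The multiplier of a peak

At a peak, $f\circ v$ has a local maximum at $z_0$. Its leading term shows that $df$ vanishes on $T_{z_0}$, even if $z_0$ is a critical point of $v$. Hence
$$\ell(\nu)=df(\nu(z_0))$$
is a nonzero continuous functional on $W^{1,3}(N)$. By maximality and (F4), it vanishes on $\ker D^N$. As $D^N$ is onto, there is a nonzero $N^*$-valued $(1,0)$-form $\psi\in L^{3/2}$ with
$$\ell(\nu)=\operatorname{Re}\int\psi\wedge D^N\nu\qquad\text{for all }\nu\in W^{1,3}(N).\tag{4.2}$$

Away from $z_0$, $\psi$ solves the adjoint Cauchy–Riemann equation. By the similarity principle, its zeros are isolated and positive. Near $z_0$ it is a continuous nonvanishing multiple of a holomorphic function on the punctured disc. Since it is integrable there, it has at most a simple pole.

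At an end $\gamma_i$, the conjugate of $\psi$ decays along an eigenfunction of the asymptotic operator with positive eigenvalue. Such eigenfunctions wind at least $\lceil\rho(\gamma_i)\rceil$ times [HWZ1; W1, §2]. Thus $\psi$ winds at most $-\lceil\rho(\gamma_i)\rceil$ times. Since $c_1^\tau(T^*\dot\Sigma\otimes N^*)=Z$, we obtain
$$\#\{\text{zeros of }\psi\text{ in }\dot\Sigma\setminus\{z_0\}\}\le Z-\kappa(v)+1.\tag{4.3}$$

For immersed curves this already gives $\kappa=1$. The next two lemmas deal with critical points.

**Lemma 4.2.** *For $J$ in a comeagre subset of $\mathcal J$, every peak has only ordinary cusps as critical points.*

*Proof.* Consider a peak for which this fails. Let its critical points be $z_1,\dots,z_m$, of orders $k_1,\dots,k_m$, so that $Z=\sum k_j$. Put $\epsilon=0$ if $z_0$ is among them and $\epsilon=1$ otherwise. If all $k_j=1$, single out a critical point that is not an ordinary cusp. These discrete data form the *type* of the peak.

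Marking $z_0$ and the critical points gives a point of $\mathcal M_{m+\epsilon}$. Near it, choose vector fields $X_1,\dots,X_{I-2Z}$ tangent to the fibres over $\mathcal J$, whose normal components at the given point form a basis $\nu_1,\dots,\nu_{I-2Z}$ of $\ker D^N$. Every nearby peak of the same type satisfies the following equations.

- (a) $\partial_s^lv(z_j)=0$ for $1\le l\le k_j$. These are $4Z$ real equations.
- (b) If $\epsilon=1$, then $d(f\circ v)(z_0)=0$. These are $2\epsilon$ equations.
- (c) If $Z=m$, then $\partial_s^3v\in\mathbb C\,\partial_s^2v$ at the singled-out point. These are two equations.
- (d) $dF(X_i)=0$ for all $i$. These are $I-2Z$ equations.

The number of equations exceeds the fibre dimension $I+2m+2\epsilon$. The excess is $2(Z-m)$ if $Z>m$, and $2$ if $Z=m$.

We show that their differentials are independent at the given point. Choose a small ball $U\subset O$ that meets the curve in one embedded disc and avoids the images of the marked points. The differentials depend continuously on the variation $\dot J$ in the $C^\infty$ topology. By the density in (F3), we may test surjectivity with arbitrary smooth $\dot J$ supported in $U$.

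*Equations (a)–(c).* It suffices to show that any finite set of derivatives $\partial_s^l\eta$ at the marked points can be prescribed on the kernel of the surjective operator
$$L(\eta,\dot J)=D_v\eta+\dot J\circ dv\circ j,$$
taken on Sobolev spaces of high order. Here $j$ is the complex structure of the domain.

Suppose a linear combination $\mu$ of these derivatives vanishes on $\ker L$. Then $\mu=\Theta\circ L$ for a distribution $\Theta$. Away from the marked points, $\Theta$ solves the adjoint equation. Varying $\dot J$ shows that it vanishes on $v^{-1}(U)$. By unique continuation, it is supported at the marked points. Hence $\mu(\eta)=0$ whenever $D_v\eta=0$ near those points.

Such local solutions have arbitrary derivatives $\partial_s^l\eta$ up to any fixed order. Indeed, this is true for $\bar\partial$, and after rescaling a small disc, $D_v$ is a small perturbation of $\bar\partial$. Thus $\mu=0$.

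*Equations (d).* Now vary $J$ without changing it along the image of $v$. The curve stays holomorphic, and (a)–(c) continue to hold. The operator $D^N$ changes to first order by
$$B\nu=\pi_N\big((\nabla_\nu\dot J)\circ dv\circ j\big).$$
Compatibility puts no restriction on the antilinear $T\to N$ component of $\dot J$, and its normal derivative can be chosen freely. So $B$ can be any real-linear bundle map $N\to\Lambda^{0,1}\otimes N$ compactly supported in $v^{-1}(U)$.

Differentiating $D^N\nu_i=0$ and using (4.2), we find that $dF(X_i)$ has derivative
$$\ell(\dot\nu_i)=-\operatorname{Re}\int\psi\wedge B\nu_i.$$
These functionals of $B$ are independent, because $\psi$ and every nontrivial real combination of the $\nu_i$ have only isolated zeros.

The offending peaks of each type therefore lie locally in submanifolds whose projection to $\mathcal J$ is Fredholm of negative index. Countably many such submanifolds cover all offending peaks. By the Sard–Smale theorem their images are meagre. $\square$

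**Lemma 4.3.** *If $(v,z_0)$ is a peak and all critical points of $v$ are ordinary cusps, then $\kappa(v)=1$.*

*Proof.* First, $z_0$ is not a cusp. Otherwise (4.1) would give
$$f\circ v=\text{const}+df(az^2)+df(bz^3)+O(|z|^4).$$
Since $df\ne0$ and $a,b$ span $\mathbb C^2$, this has no local maximum at $0$.

Let $z_1,\dots,z_Z$ be the cusps. By (4.3), it suffices to show that $\psi$ vanishes at each of them.

By (F4), the tangent vectors to $\mathcal M_0(J)$ with zero normal component form a space of dimension $2Z$. Each has the form $dv(w)$, where $w$ is a vector field with $w=\alpha_j/z+O(1)$ near $z_j$. The linearized equation says that $\bar\partial w$ is smooth, being given by the variation of the domain complex structure. If all $\alpha_j$ vanish, then $w$ is smooth and the variation is a reparametrization. By dimension, every $(\alpha_j)\in\mathbb C^Z$ therefore occurs.

Take a path $v_\varepsilon$ in $\mathcal M_0(J)$ tangent to $dv(w)$. On compact sets away from the cusps, write
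$$v_\varepsilon\circ\varphi_\varepsilon=\exp_v(\nu_\varepsilon),$$
with $\nu_\varepsilon$ normal and $\varphi_0=\mathrm{id}$. At $\varepsilon=0$ we have $\dot\varphi=-w$ and $\dot\nu=0$. The equation for a normal graph to be holomorphic has linearization $D^N$. Hence $\nu:=\ddot\nu|_{\varepsilon=0}$ satisfies $D^N\nu=0$ away from the cusps. The second derivative of $F(v_\varepsilon,\varphi_\varepsilon(z_0))$ is $\ell(\nu)$, so
$$\ell(\nu)\le0.\tag{4.4}$$

Differentiating twice in local coordinates, and using $\dot v=dv(w)$, gives
$$\nu=\pi_N\big(\ddot v-2\,d\dot v(w)+d^2v(w,w)\big)=\pi_N\big(\ddot v-d^2v(w,w)\big).$$
In cylindrical coordinates on the ends, $w$ is bounded, while $d^2v$ and $\pi_N\ddot v$ decay exponentially. So $\nu$ is of class $W^{1,3}$ there.

Near $z_j$, $\ddot v$ is bounded, and (4.1) gives
$$d^2v(w,w)=(2a+6bz)w^2+O(1),\qquad dv(w^2/z)=(2a+3bz)w^2+O(1).$$
The second vector lies in $T$. Subtracting it, we get
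$$\nu=-\frac{3\alpha_j^2}{z}\,\pi_N(b)+O(1),$$
and $\pi_N(b)\neq0$ at $z_j$.

Apply (4.2) to $\beta\nu$, where $\beta$ cuts off small discs around the cusps, and let the discs shrink. In local frames, the residue formula gives
$$\ell(\nu)=\operatorname{Re}\sum_jC_j\,\alpha_j^2\,\psi(z_j),$$
with nonzero constants $C_j$ independent of the $\alpha_j$. By (4.4) this is nonpositive for every $(\alpha_j)\in\mathbb C^Z$. Therefore every $\psi(z_j)$ is zero. $\square$

*Proof of Proposition 4.1.* By compactness and regularity, a neighbourhood of $\mathcal M_0(J_0)$ in $\mathcal M_0$ fibres over a neighbourhood of $J_0$. Its fibres $M_J$ are compact, open in $\mathcal M_0(J)$, and consist of regular curves.

Nearby curves are uniformly close in the cylindrical metric. So, after shrinking these neighbourhoods, all the curves miss a point $x_0$ far out on the end and away from the asymptotic cylinders. For the same reason, the union of the curves in each $M_J$ is closed.

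Embed a 4-ball in $W$, centred at $x_0$, whose interior meets a curve of $M_{J_0}$. Let $f\ge0$ be a radial bump function on this ball, positive in the interior, with $x_0$ as its only critical point in $\{f>0\}$. For $J$ near $J_0$, the function $f$ attains a positive maximum on the union of the curves in $M_J$. This gives a peak. Choose $J$ as in Lemma 4.2 and apply Lemma 4.3. $\square$

## 5. The multiplicity bound

Fix $J$ for which all the curves in (F3) are regular.

**Proposition 5.1.** *Every curve $v$ in $W$ satisfies $A(v)\ge\frac c2\,(v\cdot E)$. Consequently, every curve $u$ in $\mathbb C^2$ satisfies $A(u)\ge c\,\operatorname{mult}_0u$.*

*Proof.* The second statement follows from the first by (2.1).

Call a curve *bad* if it violates the first inequality, and suppose that bad curves exist. Make the following choices in order.

1. Let $a$ be the least action of a bad curve. It exists because the possible actions are discrete.
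2. Let $d$ be the largest value of $v\cdot E$ among bad curves of action $a$. It exists by (2.2).
3. Let $\chi$ be the largest Euler characteristic $\chi(\dot\Sigma)$ among curves with these values of $a$ and $d$.

The simple curve underlying a bad curve is bad. So every bad curve of action $a$ is simple. Fix the genus and ends of a curve realizing $(a,d,\chi)$, and let $M=\mathcal M_0(J)$ be the corresponding moduli space. We claim that $M$ is compact.

The ends and $d$ determine the relative homology class. Thus a sequence in $M$ subconverges to a stable building, with a main level in $W$ and possibly upper levels in $\mathbb R\times\bar Y$. Let $v'$ be the union of the punctured components of the main level. The closed components are constant or cover $E$; let $q\ge0$ be their total degree over $E$. Conservation of the intersection number and Stokes' theorem give
$$v'\cdot E=d+2q,\qquad A(v')\le a.$$

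Some component of $v'$ is therefore bad. By minimality of $a$, it is the only component and has action $a$. By maximality of $d$, we have $q=0$. The upper levels have zero $d\lambda$-energy, so their nonconstant components are branched covers of orbit cylinders.

Remove the nodal points and punctures from all components. Their Euler characteristics then sum to $\chi$. The contributions are as follows.

- The component $v'$ contributes at most $\chi$, and strictly less if it has a node.
- Each constant component contributes a negative number, by stability.
- Each cover of an orbit cylinder contributes at most zero, with equality only for an unbranched cylinder without nodes.

Hence there are no nodes or constant components, and all upper components are trivial cylinders. By stability there are no upper levels. So the limit lies in $M$, and $M$ is compact.

Proposition 4.1 gives $\kappa=1$, and Corollary 3.2 gives $d\le1$. But every curve in $W$ has action at least $c/2$, so a curve with $d\le1$ is not bad. This is a contradiction. $\square$

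## 6. Proof of Theorem A

A symmetric convex body can be approximated by bodies satisfying the assumptions of §2. All quantities in the two inequalities are continuous under this approximation, by monotonicity and scaling. So we may use the structure $J$ of §5.

Fix $d\ge1$. The set
$$P=\{(a,b)\in\mathbb Z_{\ge0}^2:a+b\le d-1\}\subset\mathbb C^2$$
has $k=d(d+1)/2$ points. Let $\varepsilon_n\to0$. By (F1), there are finite unions $u_n$ of curves through $\varepsilon_nP$ with total action at most $c_k^{\rm Alt}(K)$. We may take their components to be simple. The number of components is bounded, and so are their genera, by (F2).

Pass to an SFT limit, and let $u$ be the union of the nonconstant components of the main level. Then $A(u)\le c_k^{\rm Alt}(K)$.

Near $0$ the structure $J$ is standard, and the analytic cycles defined by $u_n$ converge to the cycle defined by $u$. On a suitable small bidisc, their Weierstrass polynomials $h_n$ converge locally uniformly to the Weierstrass polynomial $h$ of the limit cycle.

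Since $h_n$ vanishes on $\varepsilon_nP$, all its iterated forward differences at $0$ of step $\varepsilon_n$ and order at most $d-1$ vanish. Passing to the limit, all derivatives of $h$ of order at most $d-1$ vanish at $0$. Thus $\operatorname{mult}_0u\ge d$.

Summing Proposition 5.1 over the components of $u$ gives
$$d\,c(K)\le A(u)\le c^{\rm Alt}_{d(d+1)/2}(K).$$
Divide by $d$ and let $d\to\infty$. By (F1), we obtain $c(K)\le\sqrt{2\operatorname{vol}(K)}$.

Finally, suppose $\partial K$ is smooth and positively curved, and equality holds. Suppose some $x\in\partial K$ lies on no closed orbit of period $c(K)$. The same is then true on a compact neighbourhood of $\{x,-x\}$. A sufficiently small symmetric dent in this neighbourhood preserves convexity and decreases the volume. By compactness, it creates no closed orbit of period at most $c(K)$. This contradicts the inequality.

Hence $\partial K$ is Zoll, and $K$ is symplectomorphic to a ball by [ABHS]. The converse is immediate. $\square$

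## 7. Proof of Theorem B

This section is independent of §§2–6. Hamiltonians are now defined on $\mathbb R/\mathbb Z\times\mathbb C$. The vector field of $H$ is $i\nabla H$, and the action of an orbit is $\int\lambda-\int H\,dt$. We construct a smooth $H$ with three properties:

1. $\operatorname{Hess}_zH>0$, and $H=\pi|z|^2$ outside a compact set.
2. Every 1-periodic orbit has nonnegative action.
3. $\iint(H-\pi|z|^2)>0$.

### Step 1. A periodic model

Use the following data.

| $j$ | 1 | 2 | 3 | 4 |
|---|---|---|---|---|
| $e_j$ | $(1,0)$ | $(-1,1)$ | $(0,-1)$ | $(1,1)$ |
| $b_j$ | $1/6$ | $2/3$ | $1/6$ | $2/3$ |
| $L_j$ | $\frac34+2\mathbb Z$ | $\mathbb Z$ | $\frac14+2\mathbb Z$ | $\mathbb Z$ |

Let $\beta_1\ge0$ be a smooth bump of integral one supported in $(0,\frac14)$, and let $\beta_j(t)=\beta_1(t-\frac{j-1}4)$. For smooth convex functions $V_j$, consider the Hamiltonian
$$\sum_j\beta_j(t)V_j(\omega(z,e_j)).$$
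During the $j$-th quarter, $q_j=\omega(z,e_j)$ is constant and $z$ moves by $w_je_j$, where $w_j=V_j'(q_j)$. The orbit closes exactly when
$$(w_1,w_2,w_3,w_4)=(x-y,\ x,\ x+y,\ y)$$
for some $x,y$. It then encloses area $\frac12\sum w_jq_j=\frac12(x^2+y^2)$. In terms of the Legendre transforms $V_j^*$, its action is
$$\sum_jV_j^*(w_j)-\tfrac12(x^2+y^2)=\sum_j\big(V_j^*(w_j)-\tfrac12b_jw_j^2\big).\tag{7.1}$$

Now evaluate (7.1) for the piecewise linear functions
$$V_j(q)=\max_{w\in L_j}\big(wq-\tfrac12b_jw^2\big)=\frac{q^2}{2b_j}+g_j(q),\qquad g_j(q)=-\tfrac12b_j\operatorname{dist}(q/b_j,L_j)^2.$$
Each $g_j$ is periodic with mean $-1/36$. The function $V_j^*$ interpolates $\frac12b_jw^2$ linearly between the points of $L_j$. Let $B$ be the 1-periodic function equal to $u(1-u)$ on $[0,1]$. Then (7.1) equals
$$\tfrac13\Big[B(x)+B(y)+B\big(\tfrac{x+y}2-\tfrac18\big)+B\big(\tfrac{x-y}2-\tfrac38\big)\Big].$$

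The lines on which one argument is an integer cut the plane into bounded convex cells. The bracket is concave on each cell, so its minimum occurs where two arguments are integers. Its value is $11/32$ if these are $x$ and $y$. It is $3/8$ if they are $y$ and one of the last two arguments, and $7/16$ in the other cases. Thus (7.1) is at least $11/96$, and
$$\tfrac{11}{96}>\tfrac19=4\cdot\tfrac1{36}.\tag{7.2}$$

Let $Q^0$ be the quadratic Hamiltonian obtained from $V_j=q^2/(2b_j)$, and let $\Psi^0_t$ be its flow. It satisfies $Q^0_{t+1/2}(z)=Q^0_t(iz)$. For any quadratic Hamiltonian with this symmetry, $\Psi_1=-(i\Psi_{1/2})^2$. Here
$$i\Psi^0_{1/2}=\begin{pmatrix}-3/2&13/2\\-1/2&3/2\end{pmatrix}$$
has trace zero, so $\Psi_1^0=\mathrm{Id}$. Each of the four shears turns a vector through an angle in $[0,\pi)$, and these angles are not all zero. So the loop $\Psi^0$ makes exactly one turn.

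Choose $c_0\in(\frac19,\frac{11}{96})$. Let $\tilde g_j$ be $1-\eta$ times a fine mollification of $g_j$, with $\eta>0$ small, and put
$$h(t,\zeta)=c_0+\sum_j\beta_j(t)\,\tilde g_j\big(\omega(\Psi^0_t\zeta,e_j)\big).$$
The parameters $(x,y)$ of the linear orbit through $\zeta$ are linear coordinates, and $h$ is doubly periodic in them. It has positive mean, and $h+(1-\eta)Q^0\circ\Psi^0$ is convex in $\zeta$.

The substitution $z=\Psi^0_t\zeta$ identifies the 1-periodic orbits of $h$ with those of $Q^0+h\circ(\Psi^0)^{-1}$ and preserves their actions. The Legendre transform is continuous in the uniform norm. So by (7.1) and (7.2), all 1-periodic orbits of $h$ in the plane have positive action.

### Step 2. Strict convexity

Consider the quadratic Hamiltonians $\mu\big((1-s)Q^0+s\pi|z|^2\big)$ for $s\in[0,1]$ and $\mu\ge0$. Their flow is a loop making one turn exactly when the lifted rotation angle of $i\Psi_{1/2}$ is $3\pi/2$.

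This angle is nondecreasing in $\mu$, with positive derivative at elliptic matrices. It equals $\pi/2$ at $\mu=0$, and for $s>0$ it tends to infinity with $\mu$. Hence there is a unique smooth choice $\mu(s)$ giving the angle $3\pi/2$, with $\mu(0)=\mu(1)=1$. Call the resulting Hamiltonians and loops $Q^s$ and $\Psi^s$. For $s>0$, $Q^s$ is positive definite.

Since $\sqrt{Q^0_t}$ is a seminorm and $\Psi^s=\Psi^0+O(s)$, for small $s$ we have
$$\mu(s)(1-s)Q^0(\Psi^s\zeta)\ge(1-\eta)Q^0(\Psi^0\zeta)-O(s^2)|\zeta|^2.$$
The remaining term of $Q^s$ is positive definite of order $s$. We can therefore fix $s_0>0$ for which $Q^{s_0}\circ\Psi^{s_0}-(1-\eta)Q^0\circ\Psi^0$ is positive definite at all times.

### Step 3. Cutting off

Put $C_0=\max|\nabla h|+1$ and $C=C_0^2+\max|h|$. Choose cutoffs with values in $[0,1]$ such that $\chi_1=1$ on $(-\infty,1]$, $\chi_1=0$ on $[2,\infty)$, $\chi_2=1$ on $[\frac12,\frac52]$, and $\chi_2=0$ outside $[0,3]$. For $R\ge L$, define
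$$k(t,\zeta)=\chi_1(\sigma)h(t,\zeta)-C\chi_2(\sigma),\qquad \sigma=(|\zeta|-R)/L.$$
For large $L$, uniformly in $R$, we have $|\nabla k|\le C_0$. By Step 2, $Q^{s_0}\circ\Psi^{s_0}+k$ then also has positive definite Hessian.

A 1-periodic orbit of $k$ has length at most $C_0$. For large $L$ its action is nonnegative, as we check in three cases.

- If it meets $\{1\le\sigma\le2\}$, then $\chi_2=1$ along it. Its action is at least $C-C_0^2-\max|h|=0$.
- If it lies in $\{\sigma>2\}$, then it is an orbit of the autonomous function $-C\chi_2$, whose Hessian is small. It is constant and has nonnegative action.
- If it lies in $\{\sigma<1\}$, then its $k$-action is at least its $h$-action. As $L\to\infty$, such orbits subconverge in $C^1$, modulo the periods of $h$, to 1-periodic orbits of $h$. Those have positive action.

Fix such an $L$. Then $\iint k=\pi R^2\operatorname{mean}(h)+O(R)$, which is positive for large $R$.

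### Step 4. Matching with the standard rotation

We construct a Hamiltonian $G$ that generates a loop, has property 1, equals $Q^{s_0}$ near $0$, and satisfies $\iint(G-\pi|z|^2)=0$. Start from $G=Q^1=\pi|z|^2$ and decrease $s$ to $s_0$ in finitely many small steps.

Suppose $G=Q^s$ near $0$, and let $s'$ be close to $s$. Each matrix $(\Psi^s_t)^{-1}\Psi^{s'}_t$ is the time-one map of a small quadratic form. Cutting off these forms gives a compactly supported Hamiltonian loop that agrees with this linear loop near $0$. Its Hamiltonian is $C^2$-small and vanishes at $0$. Its integral is zero, because it is the Calabi invariant of the identity.

Conjugate this loop by a dilation, so that its support lies where the flow of $G$ is linear. Dilation does not change the size of the Hessian. Composing the flow of $G$ with this loop gives the Hamiltonian required for $s'$. The permitted step size is uniform on $[s_0,1]$, so the construction terminates.

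All orbits of the final $G$ are 1-periodic. They have a common action, which is zero because $G=\pi|z|^2$ at infinity. For small $\delta$, set
$$H(t,z)=G(t,z)+\delta^2k\big(t,(\Psi_t^{s_0})^{-1}z/\delta\big).$$
Its flow is the flow of $G$ composed with the rescaled flow of $k$. The actions of its 1-periodic orbits are zero or $\delta^2$ times those of $k$. So $H$ has properties 1–3.

### Step 5. The convex bodies

Put $u=H-\pi|z|^2$, and write $z_0=|z_0|e^{2\pi it}$. Let $\chi(z_0)\in[0,1]$ be a cutoff that vanishes near $0$ and equals $1$ for $\pi|z_0|^2\ge\frac12$. Define
$$K_\varepsilon=\big\{(z_0,z):\ \pi|z_0|^2+\pi|z|^2+\varepsilon^2\chi(z_0)\,u(t,z/\varepsilon)\le1\big\}.$$
In the Hessian of the defining function, the $z$-block is uniformly positive definite, the $z_0$-block is $2\pi\,\mathrm{Id}+O(\varepsilon^2)$, and the mixed block is $O(\varepsilon)$. So $K_\varepsilon$ is smooth and positively curved for small $\varepsilon$. It converges to the ball in $C^1$, and by property 3,
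$$\operatorname{vol}(K_\varepsilon)=\tfrac12-\varepsilon^4\iint u<\tfrac12.$$

Outside a thin invariant solid torus, the characteristics are Hopf circles of action $1$. Inside it, the contact form is $dt+\lambda-\varepsilon^2H(t,z/\varepsilon)\,dt$. A closed characteristic that winds $m$ times around this torus has action $m+\varepsilon^2\mathcal A$, where $\mathcal A$ is the action of an $m$-periodic orbit of $H$.

For $m=1$ this is at least $1$, by property 2. For $m\ge2$ it is at least $m(1-O(\varepsilon^2))>1$. Hence $c(K_\varepsilon)^2=1>2\operatorname{vol}(K_\varepsilon)$. $\square$
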